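\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\net}{\mathcal{N}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\inprod}[2]{\left\langle #1, #2 \right\rangle}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}

\title{Moments and tails of chaoses of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the moments of a Rademacher chaos of any order, up to
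constants depending only on the order. The result extends to independent
symmetric variables whose moments grow regularly. In particular it proves
the conjecture of Adamczak and Lata{\l}a on chaoses generated by variables
with log-concave tails.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers a question of Adamczak and Lata{\l}a about the
\emph{chaos}
\begin{equation}\label{E:chaos}
S=\sum_{i_1,\dots,i_d=1}^n a_{i_1\dots i_d}\,X^1_{i_1}\cdots X^d_{i_d},
\end{equation}
where the $X^j_i$ are independent symmetric random variables. One would
like a deterministic expression that is equivalent to $\norm{S}_p$,
uniformly in $p$, $n$ and the coefficients. For Gaussian variables such an
expression was found by Lata{\l}a \cite{La06}. For variables with
log-concave tails, Adamczak and Lata{\l}a \cite{AL} proposed one, proved it
for $d\le3$, and conjectured it for all $d$. To our knowledge the case
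$d\ge4$ has remained open, even for random signs. We prove the conjecture,
in a stronger form and for a larger class of distributions.

Our argument bears some resemblance to the work of Meckes and Szarek \cite{MS} on
polynomials in random matrices. Since a polynomial is not Lipschitz, they
truncate it at a level matched to the deviation under study. They do so in
a way that preserves the hypothesis of their concentration inequality
(convexity), and then estimate how far the truncation has moved the center
of the distribution. In our proof, the truncated polynomial
is used as a potential with which to localize the \emph{measure}. What is
preserved is then a logarithmic Sobolev inequality. The displacement of the
center becomes a sum of products of cumulant tensors, and these turn out to
be tensors of just the kind that appear in the conjecture. The chaining
arguments of \cite{La06,AL} are not needed.

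\section{Regular variables and admissible tensors}

Call a random variable $X$ \emph{$\alpha$-regular} if it is symmetric, has
variance $1$, and satisfies $\norm{X}_{2q}\le\alpha\norm{X}_q$ for all
$q\ge2$. Its \emph{profile} is the continuous nondecreasing function
\[
h(s)=\begin{cases} s, & 0\le s\le 1,\\ \norm{X}_{2s^2}, & s\ge1.\end{cases}
\]
For a random sign $h(s)=\min\{s,1\}$, and for a Gaussian variable $h(s)$ is
of order $s$. In general $h(2s)\le2\alpha^2h(s)$. Hence, with
$\beta=\log_2(2\alpha^2)$,
\begin{equation}\label{E:doubling}
h(\lambda s)\le(2\lambda)^\beta h(s)\qquad(\lambda\ge1,\ s\ge0).
\end{equation}

For $I\subseteq[d]=\{1,\dots,d\}$, an \emph{$I$-tensor} is a real array $x$
indexed by $[n]^I$. We write $\abs{x}$ for its Euclidean norm and
$\inprod{\cdot}{\cdot}$ for the corresponding inner product. For $j\in I$,
the \emph{slice} $x(j;i)$ is the $(I\setminus\{j\})$-tensor obtained by
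setting the $j$th index equal to $i$. In a product of tensors over disjoint
sets each index keeps its position. Thus
$S=\inprod{A}{X^1\otimes\dots\otimes X^d}$, where $A=(a_{i_1\dots i_d})$.

Let $h^j_i$ be the profile of $X^j_i$, and let $p\ge2$. We say that an
$I$-tensor $x$ is \emph{$p$-admissible} in the following two cases:
\begin{itemize}
\item $I=\{j\}$, and $\abs{x_i}\le h^j_i(y_i)$ for some $y_i\ge0$ with
$\sum_iy_i^2\le p$;
\item $I$ has at least two elements, $\abs{x}^2\le p$, and every slice of
$x$ has norm at most $1$.
\end{itemize}
Define the norm
\[
\norm{A}_{(p)}=\max_{\cP}\ \sup\Bigl\{\Bigl\langle A,\bigotimes_{I\in\cP}x^I
\Bigr\rangle:\ x^I\text{ is a $p$-admissible $I$-tensor}\Bigr\},
\]
where $\cP$ runs over the partitions of $[d]$. If $d=0$, we set
$\norm{A}_{(p)}=\abs{A}$.

Note that the conditions in the second case imply admissibility also when
$I$ is a singleton. In particular, every tensor with $\abs{x}\le1$ is
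admissible. Contracting one index of $A$ with an admissible vector does not
increase $\norm{A}_{(p)}$. Finally, \eqref{E:doubling} gives
\begin{equation}\label{E:2p}
\norm{A}_{(2p)}\le(2\sqrt2)^{\beta d}\norm{A}_{(p)}.
\end{equation}

\section{Chaoses: the main result}

Throughout, $C$ and $c$ denote positive constants that depend only on $d$
and $\alpha$ and may differ between occurrences. They never depend on $n$,
$p$ or $A$.

\begin{thm}\label{T:main}
Let $X^j_i$, $j\in[d]$, $i\in[n]$, be independent $\alpha$-regular random
variables, and let $S$ be given by \eqref{E:chaos}. Then for every $p\ge2$,
\[
c\norm{A}_{(p)}\le\norm{S}_p\le C\norm{A}_{(p)}.
\]
\end{thm}

Decoupling extends this to all multilinear polynomials, and two-sided
moment bounds yield two-sided tail bounds.

\begin{cor}\label{T:tails}
Let $X=(X_1,\dots,X_n)$ have independent $\alpha$-regular coordinates, and
let $P=\sum_{k=1}^d\inprod{A_k}{X^{\otimes k}}\neq0$, where each $A_k$ is
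symmetric and vanishes whenever two indices coincide. Put
$m_p=\sum_k\norm{A_k}_{(p)}$, taking $h^j_i$ to be the profile of $X_i$.
Then for $p\ge2$ we have $c\,m_p\le\norm{P}_p\le C\,m_p$, and
\[
\Prob\bigl[\abs{P}\ge Cm_p\bigr]\le e^{-p},\qquad
\Prob\bigl[\abs{P}\ge c\,m_p\bigr]\ge e^{-Cp}.
\]
\end{cor}

\noindent{\bf Remarks:}
\begin{enumerate}
\item For random signs the two cases of admissibility merge: each factor
$x^I$ has norm at most $\sqrt p$ and slices of norm at most $1$.
Corollary \ref{T:tails} thus describes the tails of every function of
bounded degree on $\{-1,1\}^n$.

\item For Gaussian variables all admissible tensors have norm at most
$C\sqrt p$. So Theorem \ref{T:main} contains the upper bound of
\cite{La06}, which is not used in our proof.

\item The distributions enter $\norm{A}_{(p)}$ only through the blocks of
size one. They need not be identical, and their tails may be heavier than
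exponential. For instance, every normalized symmetric Weibull law is
$\alpha$-regular for some $\alpha$.

\item We do not determine the dependence of the constants on $d$ and
$\alpha$. In particular, the theorem is not uniform over very sparse
variables. Nor do we treat coefficients in a Banach space, for which see
\cite{ALM}.
\end{enumerate}

\section{The background and the consequences}

We first recall the conjecture of \cite{AL}. A symmetric variable $X$ has
\emph{log-concave tails} if $N(t)=-\log\Prob[\abs{X}\ge t]$ is a convex
function from $[0,\infty)$ to $[0,\infty]$. Normalize $X$ so that
$\inf\{t:N(t)\ge1\}=1$. Put $\widehat N(t)=t^2$ for $t\le1$ and
$\widehat N(t)=N(t)$ for $t>1$. Given a partition $\{I_1,\dots,I_k\}$ of
$[d]$ and elements $j_l\in I_l$, consider
\begin{equation}\label{E:AL}
\sup\Bigl\{\inprod{A}{x^1\otimes\dots\otimes x^k}:\
\sum_i\widehat N^{j_l}_i\bigl(\abs{x^l(j_l;i)}\bigr)\le p
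\ \text{ for }l=1,\dots,k\Bigr\},
\end{equation}
where $x^l$ is an $I_l$-tensor. Let $\norm{A}^N_p$ be the sum of these
suprema over all partitions and all choices of the $j_l$. Adamczak and
Lata{\l}a proved that $\norm{S}_p\ge c_d\norm{A}^N_p$ for all $d$ and
$p\ge2$, and conjectured the reverse inequality.

\begin{cor}\label{T:AL}
If the $X^j_i$ are independent, symmetric, and have log-concave tails
normalized as above, then $\norm{S}_p\le C_d\norm{A}^N_p$ for all $d\ge1$
and $p\ge2$.
\end{cor}

\begin{proof}
Let $X$ be one of the variables, and put $t_q=\sup\{t:N(t)\le q\}$. Then
$t_1=1$ and $N(t_q)\le q$. By convexity, $t_{\lambda q}\le\lambda t_q$ for
$\lambda\ge1$. Hence $\Prob[\abs{X}>\lambda t_q]\le e^{-\lambda q}$, and it
follows that $t_q/e\le\norm{X}_q\le2t_q$ for $q\ge1$. Thus
$\sigma=\norm{X}_2\le4$, the variable $X/\sigma$ is $4e$-regular, and its
profile satisfies
\[
\widehat N\bigl(\sigma h(s)/4\bigr)\le s^2\qquad(s\ge0).
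\]
Consequently, if the entries of a $p$-admissible $I$-tensor are multiplied
by $\prod_{j\in I}(\sigma^j_{i_j}/4)$, the result satisfies the constraint
in \eqref{E:AL}. Now apply Theorem \ref{T:main} to the variables
$X^j_i/\sigma^j_i$.
\end{proof}

For $d=1$, two-sided estimates are due to Montgomery-Smith \cite{Mo} and
Hitczenko \cite{Hi} for signs, to Gluskin and Kwapie\'n \cite{GK} for
log-concave tails, and to Lata{\l}a \cite{La97} in general. The case $d=2$
was settled by Lata{\l}a \cite{La99} for log-concave tails and by Meller
\cite{Me} for regular moments. The case $d=3$ of Corollary \ref{T:AL} is in
\cite{AL}. For arbitrary $d$, two-sided estimates were available for
Gaussian variables \cite{La06} (see \cite{Le} for another proof), for
exponential variables \cite{AL}, and for log-convex tails \cite{KL}.

There are also many upper bounds for polynomials in more general variables,
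for example \cite{AW,GSS,DW}. For signs, comparison with a Gaussian chaos
gives an upper bound in every order, but it cannot detect boundedness. For
a single monomial it gives $p^{d/2}$ in place of $1$.

Several of our tools have a history. The variational problem in Lemma
\ref{T:local} is of the type studied by Rothaus \cite{Ro}, and we combine
it with the usual ground state substitution. Decompositions of a measure
into well-behaved pieces at a small cost in entropy were developed, in
other forms and for other purposes, by Austin \cite{Au} and Eldan
\cite{El}. Appell polynomials are classical (see \cite{AT}), and iterating
a Sobolev-type inequality to control polynomials is the method of
\cite{AW}. Our argument for the lower bound is of a standard kind; compare
\cite{AL}.

\section{The proof: a special case}

We first prove the upper bound for smooth functions of Gaussian variables.
In this section constants may also depend on the number $D$ below.

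\begin{prop}\label{T:smooth}
Let $h^j_i$ be profiles of $\alpha$-regular variables. Let $T^j_i:\R\to\R$
be odd smooth functions such that each pair $(T,h)=(T^j_i,h^j_i)$ satisfies
\begin{equation}\label{E:T}
\abs{T(s)}\le Dh(\abs{s}),\quad
\abs{T'(s)}\le D(1+\abs{s})^\beta,\quad
\abs{T''(s)-sT'(s)}\le D\abs{T(s)}.
\end{equation}
Let $Y^j_i=T^j_i(g^j_i)$, where the $g^j_i$ are independent standard
Gaussian variables. Then for $p\ge2$,
\[
\norm{\inprod{A}{Y^1\otimes\dots\otimes Y^d}}_p\le C\norm{A}_{(p)}.
\]
\end{prop}

The idea is to find a measure under which the chaos is typically as large
as its $p$th moment, and whose entropy is $O(p)$. Conditioning on a large
deviation would achieve this, but might destroy concentration. The next
lemma shows that concentration can be kept.

Write $\gamma$ for the standard Gaussian measure, $H(\nu)$ for the relative
entropy of $\nu$ with respect to $\gamma$, and
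$\Ent_\nu(u)=\int u\log u\,d\nu-\int u\,d\nu\,\log\int u\,d\nu$. Recall
Gross's inequality \cite{Gr}:
$\Ent_\gamma(u^2)\le2\int\abs{\nabla u}^2d\gamma$.

\begin{lemma}\label{T:local}
Let $V:\R^N\to\R$ be bounded and measurable. Let $f_0$ be locally
Lipschitz, with $\int f_0^2\,d\gamma=1$ and
$\int\abs{\nabla f_0}^2d\gamma<\infty$. Then there is a compactly supported
probability measure $\nu$ such that
\begin{equation}\label{E:value}
\int V\,d\nu-H(\nu)\ge\int Vf_0^2\,d\gamma
-4\int\abs{\nabla f_0}^2d\gamma-1
\end{equation}
and, for every smooth $\psi$,
\begin{equation}\label{E:lsi}
\Ent_\nu(\psi^2)\le4\int\abs{\nabla\psi}^2d\nu.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega$ be a ball centered at the origin. For $u\in H^1_0(\Omega)$ put
\[
J(u)=\int Vu^2\,d\gamma+\Ent_\gamma(u^2)-4\int\abs{\nabla u}^2d\gamma,
\]
and let $\lambda$ be the supremum of $J$ subject to $\int u^2d\gamma=1$.
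Multiplying $f_0$ by a cutoff function and normalizing, we see that
$\lambda$ is at least the right side of \eqref{E:value} if $\Omega$ is
large enough. Fix such an $\Omega$.

By Gross's inequality, $J(u)\le\sup V-2\int\abs{\nabla u}^2d\gamma$ for
normalized $u$, so a maximizing sequence is bounded in $H^1_0(\Omega)$. By
the Rellich--Kondrachov theorem, a subsequence converges weakly in $H^1_0$
and strongly in $L_r$ for some $r>2$. Along it the first two terms of $J$
converge, and the Dirichlet integral is lower semicontinuous. So the
supremum is attained at some $f$. Put $\nu=f^2\gamma$. Gross's inequality
gives $\lambda=J(f)\le\int V\,d\nu-H(\nu)$, which proves \eqref{E:value}.

By homogeneity, $J(u)\le\lambda\int u^2d\gamma$ for all
$u\in H^1_0(\Omega)$, with equality at $f$. Take
$u=f(1+\varepsilon\psi^2)$ and differentiate at $\varepsilon=0$. This
yields
\[
\int(V+\log f^2)f^2\psi^2\,d\gamma
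-4\int\nabla f\cdot\nabla(f\psi^2)\,d\gamma=\lambda\int f^2\psi^2\,d\gamma.
\]
We also have the identities
\begin{align*}
\abs{\nabla(f\psi)}^2&=\nabla f\cdot\nabla(f\psi^2)+f^2\abs{\nabla\psi}^2,\\
\Ent_\gamma(f^2\psi^2)&=\int f^2\psi^2\log f^2\,d\gamma+\Ent_\nu(\psi^2).
\end{align*}
Together these give
\[
J(f\psi)-\lambda\int f^2\psi^2\,d\gamma
=\Ent_\nu(\psi^2)-4\int\abs{\nabla\psi}^2d\nu.
\]
The left side is nonpositive, and \eqref{E:lsi} follows.
\end{proof}

Write $\norm{\cdot}_{q,\nu}$ for the norm of $L_q(\nu)$. We shall use
\eqref{E:lsi} only through the inequalities
\begin{equation}\label{E:Lq}
\norm{F-\E_\nu F}_{q,\nu}\le C_q\bigl\Vert\,\abs{\nabla F}\,\bigr\Vert_{q,\nu},
\qquad q=2,4,8,\dots,
\end{equation}
for smooth $F$. For $q=2$ this is the Poincar\'e inequality
$\Var_\nu F\le2\E_\nu\abs{\nabla F}^2$, obtained by linearizing
\eqref{E:lsi}. For $q\ge4$ and centered $F$, apply the Poincar\'e
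inequality to $F^{q/2}$. With H\"older's inequality this gives
\[
\norm{F}_{q,\nu}^q\le\tfrac{q^2}{2}\norm{F}_{q,\nu}^{q-2}
\bigl\Vert\,\abs{\nabla F}\,\bigr\Vert_{q,\nu}^2+\norm{F}_{q/2,\nu}^q,
\]
and \eqref{E:Lq} follows by induction.

\begin{proof}[Proof of Proposition \ref{T:smooth}]
We use induction on $d$, the case $d=0$ being trivial. Regard
$S=\inprod{A}{Y^1\otimes\dots\otimes Y^d}$ as a function of
$g\in\R^{dn}$. Norms without the subscript $\nu$ refer to $\gamma$. Put
$t=\norm{S}_p$, and assume as we may that $t>0$.

\medskip\noindent\emph{Step 1: truncation and localization.}
Let $\cL=\Delta-g\cdot\nabla$. Then $\cL S$ is a sum of $d$ chaoses. In the
$j$th of them, each $T=T^j_i$ is replaced by the odd function $T''-sT'$.
Condition on everything except the signs of the $g^j_i$, $i\in[n]$. The
contraction principle \cite[Theorem 4.4]{LT} and \eqref{E:T} then show that
$\norm{\cL S}_p\le dDt$.

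Let $f_0=(\abs{S}/t)^{p/2}$. All the functions involved grow polynomially,
so Gaussian integration by parts and H\"older's inequality give
\[
\int\abs{\nabla f_0}^2d\gamma
=\frac{p^2}{4t^p}\,\E\abs{S}^{p-2}\abs{\nabla S}^2
=-\frac{p^2}{4(p-1)t^p}\,\E\bigl[\abs{S}^{p-2}S\,\cL S\bigr]
\le\frac{dDp}{2}.
\]
The measure $f_0^2\gamma$ gives mass at most $2^{-p}\le1/4$ to the set
$\{\abs{S}\le t/2\}$. Set $K=16dD+4$ and apply Lemma \ref{T:local} with the
truncated polynomial
\[
V=Kp\,\min\{\abs{S}/t,\,1\}.
\]
The right side of \eqref{E:value} is at least
$\frac38Kp-2dDp-1\ge\frac14Kp$. So the resulting measure $\nu$ satisfies
$H(\nu)\le Kp$ and $\E_\nu\min\{\abs{S}/t,1\}\ge1/4$. In particular,
\begin{equation}\label{E:large}
\nu\bigl[\abs{S}\ge t/8\bigr]\ge1/8.
\end{equation}
It remains to show that $\abs{S}\le C\norm{A}_{(p)}$ outside a set of
$\nu$-measure less than $1/8$.

\medskip\noindent\emph{Step 2: removing $O(p)$ coordinates.}
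Let $m=\E_\nu g$. The entropy inequality gives
$\inprod{\theta}{m}\le H(\nu)+\abs{\theta}^2/2$ for all $\theta$, whence
$\abs{m}^2\le2Kp$. So each set $E_j=\{i:\abs{m^j_i}>1\}$ has at most $2Kp$
elements. Write $Y^j=U^j+Z^j$, where $U^j$ is supported on $E_j$ and $Z^j$
on its complement. Then
\[
S=S_0+\sum_{j=1}^dS_j,\qquad S_0=\inprod{A}{Z^1\otimes\dots\otimes Z^d},
\]
where $S_j=S_j[U^j]$ and
\[
S_j[x]=\inprod{A}{Z^1\otimes\dots\otimes Z^{j-1}\otimes x\otimes
Y^{j+1}\otimes\dots\otimes Y^d}.
\]

Fix $j\ge1$ with $E_j\ne\emptyset$. Let $\cK\subset\R^{E_j}$ be the convex
hull of the $p$-admissible $\{j\}$-tensors supported on $E_j$. It is a
symmetric convex body. Under $\gamma$, replacing $Y^k$ by $Z^k$ amounts to
taking a conditional expectation. Hence the induction hypothesis gives
\[
\norm{S_j[x]}_p\le C\norm{A}_{(p)}\qquad(x\in\cK).
\]
By the usual volume argument there is a set $\net\subset\cK$ of at most
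$5^{2Kp}$ points such that $\cK\subset\net+\frac12\cK$. Thus
$\sup_{x\in\cK}\abs{S_j[x]}\le2\max_{x\in\net}\abs{S_j[x]}$, and a union
bound in $L_p$ gives
\[
\Bigl\Vert\sup_{x\in\cK}\abs{S_j[x]}\Bigr\Vert_p
\le2\cdot5^{2K}\max_{x\in\net}\norm{S_j[x]}_p\le C\norm{A}_{(p)}.
\]
Let $\rho=\max\{1,(p^{-1}\sum_{i\in E_j}(g^j_i)^2)^{1/2}\}$. By
\eqref{E:doubling} and \eqref{E:T}, we have $U^j\in D(2\rho)^\beta\cK$.
Moreover $\norm{\rho^\beta}_p\le C$, because $E_j$ has at most $2Kp$
elements. Under $\gamma$, the variable $\rho$ is independent of the
supremum above. We conclude that $\norm{S_j}_p\le C\norm{A}_{(p)}$, and so
$\norm{S-S_0}_p\le C_1\norm{A}_{(p)}$.

To pass to $\nu$, use the standard inequality
$\nu(F)\log(1/\gamma(F))\le H(\nu)+\log2$, valid for every event $F$. For
$u>1$ it gives, together with Markov's inequality,
\begin{equation}\label{E:rest}
\nu\bigl[\abs{S-S_0}>uC_1\norm{A}_{(p)}\bigr]
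\le\frac{Kp+\log 2}{p\log u}\le\frac1{20},
\end{equation}
where the last bound holds once $u$ is a large enough constant.

\medskip\noindent\emph{Step 3: Appell polynomials.}
By \eqref{E:Lq}, $\norm{g^j_i-m^j_i}_{q,\nu}\le C_q$ for every $q$. In view
of \eqref{E:doubling} and \eqref{E:T}, therefore,
\begin{equation}\label{E:weights}
\norm{Z^j_i}_{q,\nu}+\norm{(T^j_i)'(g^j_i)}_{q,\nu}\le C_q
\qquad(i\notin E_j).
\end{equation}
Here and below $C_q$ may also depend on $d,\alpha,D$.

For $\theta=(\theta^1,\dots,\theta^d)\in\R^{dn}$ put
\[
\Lambda(\theta)=\log\E_\nu e^{\inprod{\theta}{Z}},\qquad
\Phi(\theta)=e^{\inprod{\theta}{Z}-\Lambda(\theta)}.
\]
These are smooth, since $\nu$ has compact support. Let $\nabla_J$ denote
differentiation once in each of the vectors $\theta^j$, $j\in J$. Define
the deterministic $J$-tensor $\kappa_J=\nabla_J\Lambda(0)$ and the random
$J$-tensor $W_J=\nabla_J\Phi(0)$. Thus $W_\emptyset=1$, and $W_J$ is a
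polynomial in the $Z^j$, $j\in J$. Differentiate the four identities
\[
\E_\nu\Phi=1,\qquad
\frac{\partial\Phi}{\partial Z^j_i}=\theta^j_i\Phi,\qquad
\frac{\partial\Lambda}{\partial\theta^j_i}=\E_\nu[Z^j_i\Phi],\qquad
e^{\inprod{\theta}{Z}}=\Phi e^{\Lambda}
\]
at $\theta=0$. For $j\in J$ and any $J$-tensor $B$ we obtain
\begin{gather}
\E_\nu W_J=0,\qquad
\frac{\partial}{\partial Z^j_i}\inprod{B}{W_J}
=\inprod{B(j;i)}{W_{J\setminus\{j\}}},\label{E:appell}\\
\kappa_J(j;i)=\E_\nu\bigl[Z^j_i\,W_{J\setminus\{j\}}\bigr],\label{E:cumulant}\\
Z^1\otimes\dots\otimes Z^d=\sum_{J\subseteq[d]}\ \sum_{\cP}\
W_J\otimes\bigotimes_{I\in\cP}\kappa_I,\label{E:expand}
\end{gather}
where in the last line $\cP$ runs over the partitions of $[d]\setminus J$.

We claim that for every $J$, every deterministic $J$-tensor $B$ and
$q=2,4,8,\dots$,
\begin{equation}\label{E:wick}
\norm{\inprod{B}{W_J}}_{q,\nu}\le C_q\abs{B}.
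\end{equation}
This is clear for $J=\emptyset$. Otherwise use \eqref{E:Lq} and
\eqref{E:appell}, followed by the triangle inequality in $L_{q/2}$ and
H\"older's inequality:
\[
\norm{\inprod{B}{W_J}}_{q,\nu}^2\le C_q\sum_{j\in J}\sum_{i\notin E_j}
\norm{(T^j_i)'(g^j_i)}_{2q,\nu}^2\,
\norm{\inprod{B(j;i)}{W_{J\setminus\{j\}}}}_{2q,\nu}^2.
\]
Since $\sum_i\abs{B(j;i)}^2=\abs{B}^2$, the claim follows from
\eqref{E:weights} by induction on the size of $J$.

\medskip\noindent\emph{Step 4: the cumulants are admissible.}
Fix $j\in I\subseteq[d]$. Let $\cG$ be the $\sigma$-algebra generated by the
$g^k$, $k\ne j$, and put $b_i=\E_\nu[Z^j_i\mid\cG]$. The tensor
$W_{I\setminus\{j\}}$ is $\cG$-measurable. So \eqref{E:cumulant}, H\"older's
inequality and \eqref{E:wick} with $q=4$ give
\begin{equation}\label{E:slice}
\abs{\kappa_I(j;i)}=\sup_{\abs{B}\le1}
\E_\nu\bigl[b_i\inprod{B}{W_{I\setminus\{j\}}}\bigr]
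\le C\norm{b_i}_{4/3,\nu}.
\end{equation}
By \eqref{E:weights}, every slice of $\kappa_I$ therefore has norm at most
$C$.

To bound $\abs{\kappa_I}$, let $u_i$ be the conditional density of $g^j_i$
given $\cG$, under $\nu$, with respect to the one-dimensional Gaussian
measure $\gamma_1$. Let $H_i=\int u_i\log u_i\,d\gamma_1$. Since $\gamma$ is
a product measure, the chain rule and the superadditivity of relative
entropy give
\[
\sum_i\E_\nu H_i\le H(\nu)\le Kp.
\]
For $i\in E_j$ we have $b_i=0$. For $i\notin E_j$, we use
$\int T^j_i\,d\gamma_1=0$ and the standard bound
$\int(\sqrt{u_i}-1)^2d\gamma_1\le H_i$ to get
\[
\abs{b_i}=\abs{\int T^j_i\,(\sqrt{u_i}-1)(\sqrt{u_i}+1)\,d\gamma_1}
\le\sqrt{H_i}\,\Bigl(\E_\nu\bigl[(Z^j_i)^2\mid\cG\bigr]^{1/2}+C\Bigr).
\]
H\"older's inequality, with $\frac34=\frac12+\frac14$, and
\eqref{E:weights} now yield $\norm{b_i}_{4/3,\nu}^2\le C\,\E_\nu H_i$.
Squaring \eqref{E:slice} and summing over $i$, we find
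$\abs{\kappa_I}^2\le Cp$. Thus $\kappa_I/C$ is $p$-admissible for every
nonempty $I$.

\medskip

Finally, pair \eqref{E:expand} with $A$. Each term has the form
$\inprod{B}{W_J}$, where $B$ is the contraction of $A$ with
$\bigotimes_{I\in\cP}\kappa_I$. Tensors of norm at most $1$ are admissible,
so Step 4 gives
\[
\abs{B}=\sup_{\abs{x}\le1}\Bigl\langle A,\ x\otimes\bigotimes_{I\in\cP}
\kappa_I\Bigr\rangle\le C\norm{A}_{(p)}.
\]
By \eqref{E:wick}, $\norm{S_0}_{2,\nu}\le C\norm{A}_{(p)}$. Markov's
inequality and \eqref{E:rest} then show that
$\nu[\abs{S}>C\norm{A}_{(p)}]\le1/10$ for a suitable $C$. Comparing with
\eqref{E:large}, we obtain $t\le8C\norm{A}_{(p)}$.
\end{proof}

\section{The general case: comparison and the lower bound}

An arbitrary regular variable is dominated by one of the kind just treated.

\begin{lemma}\label{T:model}
Let $X$ be $\alpha$-regular with profile $h$, and let $g$ be a standard
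Gaussian variable. There is an odd smooth function $T$ that satisfies
\eqref{E:T} with $D=D(\alpha)$, and such that
\[
\Prob[\abs{X}>t]\le C\,\Prob[e\abs{T(g)}>t]\qquad(t>0).
\]
\end{lemma}

\begin{proof}
Extend $h$ to an odd function. Fix a smooth probability density $\varphi$
supported in $[1,2]$, and put $T(s)=\int h(su)\varphi(u)\,du$. Then $T$ is
odd, it is linear on $[-\frac12,\frac12]$, and
$h(s)\le T(s)\le2\alpha^2h(s)$ for $s\ge0$. For $s>0$ we can write
$T(s)=s^{-1}\int h(v)\varphi(v/s)\,dv$. This shows that $T$ is smooth and
that
\[
\abs{sT'(s)}+\abs{s^2T''(s)}\le Ch(2s)\le CT(s).
\]
Together with \eqref{E:doubling}, these facts give \eqref{E:T}.

If $t<e$, then $\Prob[e\abs{T(g)}>t]\ge\Prob[\abs{g}>1]$, which suffices.
Otherwise let $s=\sup\{r:eh(r)\le t\}\ge1$. If $s=\infty$, then
$\abs{X}\le t$ almost surely. If $s<\infty$, then $t=e\norm{X}_{2s^2}$, and
Markov's inequality gives
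\[
\Prob[\abs{X}>t]\le e^{-2s^2}\le C\,\Prob[\abs{g}>s]
\le C\,\Prob[e\abs{T(g)}>t].\qedhere
\]
\end{proof}

The lower bound is proved one block of the partition at a time.

\begin{lemma}\label{T:lower}
In the setting of Theorem \ref{T:main}, let $I\subseteq[d]$ be nonempty,
let $B$ be an $I$-tensor, and let $x$ be a $p$-admissible $I$-tensor. Then
\[
\Bigl\Vert\Bigl\langle B,\bigotimes_{j\in I}X^j\Bigr\rangle\Bigr\Vert_p
\ge c\abs{\inprod{B}{x}}.
\]
\end{lemma}

\begin{proof}
Suppose first that $I=\{j\}$, and drop the superscript. By symmetry we may
assume $B_i\ge0$. Let $\abs{x_i}\le h_i(y_i)$ with $\sum y_i^2\le p$. Define
\[
\phi_i=\begin{cases}1+y_i\sgn X_i, & y_i\le1,\\[2pt]
(X_i)_+^{q_i}\big/\E(X_i)_+^{q_i},\quad q_i=2y_i^2, & y_i>1.\end{cases}
\]
Then $\phi_i\ge0$ and $\E\phi_i=1$. In the first case
$\E\phi_i^2\le1+y_i^2$ and $\E\phi_iX_i=y_i\E\abs{X_i}\ge cy_i$. In the
second, $\E\phi_i^2\le2\alpha^{2q_i}$ and
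$\E\phi_iX_i\ge\norm{X_i}_{q_i}$. So $\phi=\prod_i\phi_i$ satisfies
$\norm{\phi}_1=1$ and $\norm{\phi}_2\le e^{Cp}$. By interpolation,
$\norm{\phi}_{p/(p-1)}\le\norm{\phi}_2^{2/p}\le C$. Hence
\begin{equation}\label{E:linear}
\Bigl\Vert\sum_iB_iX_i\Bigr\Vert_p\ge c\,\E\Bigl[\phi\sum_iB_iX_i\Bigr]
\ge c\sum_i\abs{B_i}h_i(y_i)\ge c\abs{\inprod{B}{x}}.
\end{equation}

Now let $I$ have at least two elements, and fix $j\in I$. Write the chaos
as $\sum_iX^j_iQ_i$, where $Q_i$ is the chaos in the remaining variables
with coefficients $B(j;i)$. We have $\norm{Q_i}_2=\abs{B(j;i)}$. Also
$\norm{Q_i}_4\le C\norm{Q_i}_2$, by iterating the same bound for linear
forms with Minkowski's inequality. Thus $\E\abs{Q_i}\ge c\abs{B(j;i)}$. The
numbers $y_i=\abs{x(j;i)}$ lie in $[0,1]$ and satisfy $\sum y_i^2\le p$.
Applying \eqref{E:linear} conditionally on the $Q_i$, we get
\[
\Bigl\Vert\sum_iX^j_iQ_i\Bigr\Vert_p\ge c\sum_iy_i\,\E\abs{Q_i}
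\ge c\sum_i\abs{x(j;i)}\abs{B(j;i)}\ge c\abs{\inprod{B}{x}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
For the lower bound, fix a partition $\cP$ and admissible tensors $x^I$,
$I\in\cP$. By Lemma \ref{T:lower}, applied conditionally on the other
variables, replacing $\bigotimes_{j\in I}X^j$ by $x^I$ increases the $L_p$
norm by at most a constant factor. Do this for each $I\in\cP$ in turn.

For the upper bound we use the comparison principle \cite[Lemma 4.6]{LT}.
It states that if $(\eta_i)$ and $(\xi_i)$ are sequences of independent
symmetric variables, and $\Prob[\abs{\eta_i}>t]\le M\Prob[\abs{\xi_i}>t]$
for some $M\ge1$ and all $i$ and $t>0$, then
$\norm{\sum b_i\eta_i}_p\le M\norm{\sum b_i\xi_i}_p$ for all scalars $b_i$.
Take $T^j_i$ from Lemma \ref{T:model}, and apply this principle
conditionally for $j=1,\dots,d$ in turn. We obtain
\[
\norm{S}_p\le C\norm{\inprod{A}{Y^1\otimes\dots\otimes Y^d}}_p,
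\]
and Proposition \ref{T:smooth} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{T:tails}]
Let $P_k=\inprod{A_k}{X^{\otimes k}}$. For $\delta\in[-1,1]$, let the
$\eta_i$ be independent signs of mean $\delta$, independent of $X$. Then
$\sum_k\delta^kP_k$ is the average over $\eta$ of $P$ evaluated at
$(\eta_iX_i)_i$. So its $L_p$ norm is at most $\norm{P}_p$. Polynomial
interpolation in $\delta$ gives $\norm{P_k}_p\le C\norm{P}_p$.

By Kwapie\'n's decoupling theorem \cite{Kw}, $\norm{P_k}_p$ is equivalent,
up to constants depending only on $k$, to the $L_p$ norm of
$\inprod{A_k}{X^1\otimes\dots\otimes X^k}$, where the $X^j$ are independent
copies of $X$. The moment bounds now follow from Theorem \ref{T:main}, and
the first tail bound from Markov's inequality. For the second, the
Paley--Zygmund inequality and \eqref{E:2p} give
\[
\Prob\bigl[\abs{P}\ge\tfrac12\norm{P}_p\bigr]
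\ge(1-2^{-p})^2\left(\frac{\norm{P}_p}{\norm{P}_{2p}}\right)^{2p}
\ge e^{-Cp}.\qedhere
\]
\end{proof}

\end{document}
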